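# The convex hull peeling median: exact rates and a central limit theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the accuracy of the convex hull peeling median of an i.i.d. sample of size $n$ from an elliptically symmetric density. In dimension $d\ge3$ the error has exact order $n^{-1/d}$. In the plane it has order $(\log n/n)^{1/2}$ and is asymptotically normal, with a variance that involves the radial density only through its value at the centre. The estimator is therefore $\sqrt n$-consistent in no dimension. The approach represents the layers as value functions of a control problem for martingales and follows them through all scales, down to the last layer.

## 1. Introduction, main results

Given a finite set $\mathcal X\subset\mathbb R^d$, $d\ge2$, put $K_1=\operatorname{conv}\mathcal X$ and $K_{k+1}=\operatorname{conv}(\mathcal X\cap\operatorname{int}K_k)$. The last nonempty set in this sequence is the *core*, and the mean of its vertices is the *convex hull peeling median*. This affine equivariant estimator goes back to Barnett [5] and is one of the classical multivariate medians [10, 15]. The first question about any such estimator is how far it lies from the centre of the population. For the halfspace median the answer is $n^{-1/2}$ [3]. For the peeling median, to our knowledge, no rate has been known.

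The layers themselves have received more attention. Schreiber and Yukich [14] identified the paraboloid growth process as the scaling limit of the first layer in a ball, and obtained variance asymptotics and central limit theorems. Calka and Quilan [8] extended this theory to any fixed number of layers. Dalal [9] showed that there are of order $n^{2/(d+1)}$ layers. Calder and Smart [7] proved that they converge to a solution of a curvature flow. For radial densities with bounded support this gives consistency of the median, without a rate.

In this paper we find the exact rate in every dimension, and the limit law in the plane. This goes beyond the work above in three ways. First, the median depends on all the layers, including those at the point where the limiting flow becomes singular. Second, the layers must be located to the precision of their random fluctuations. Third, we treat i.i.d. samples and allow unbounded support, so that Gaussian and heavy-tailed data are covered.

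### 1.1. Terminology

Let $p:[0,\infty)\to(0,\infty)$ be of class $C^2$ and let $r_0\in[1,\infty]$. Suppose that $p(|x|)\mathbf 1_{|x|<r_0}$ is a probability density on $\mathbb R^d$ and that:

- **(R1)** $r|(\log p)'(r)|+r^2|(\log p)''(r)|\le C(1+|\log p(r)|)^C$;
- **(R2)** if $r_0=\infty$, then for some $\kappa>0$ the function $r^{d+\kappa}p(r)$ is eventually nonincreasing.

Let $\mathcal C_n$ and $m_n$ be the core and the peeling median of $n$ i.i.d. points with this density. Write $B_r$ for the centred ball of radius $r$. The letters $c,C$ denote positive constants that may change from line to line.

### 1.2. Limit theory for the peeling median

**Theorem 1.1.** *Let $d\ge3$. For every $q$ there is $C_q$ such that*
$$\mathbb P\big[\mathcal C_n\not\subset B_{tn^{-1/d}}\big]\le C_q\,t^{-q},\qquad 1\le t\le n^{1/d}.$$
*Moreover, $\lim_{t\downarrow0}\limsup_{n}\mathbb P[\,|m_n|\le tn^{-1/d}]=0$.*

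**Theorem 1.2.** *Let $d=2$. There is a universal constant $\sigma_*^2\in[2/(9\pi),\infty)$ such that*
$$\Big(\frac{n\,p(0)}{\log n}\Big)^{1/2}m_n\ \xrightarrow{\ \mathcal D\ }\ \mathcal N(0,\sigma_*^2I).$$
*The same holds with $m_n$ replaced by any point of $\mathcal C_n$.*

**Remarks.** (i) *Scaling.* Measure length in units of $n^{-1/d}$. While the number of remaining points falls from $2j$ to $j$, the centre of the layer moves by about $j^{1/d-1/2}$. Near the origin nothing pulls it back. For $d\ge3$ the last steps dominate. For $d=2$ each of the $\log n$ scales contributes equally.

(ii) *Limitations.* We do not obtain a limit law for $d\ge3$, a closed form for $\sigma_*^2$, or results for densities without elliptical symmetry.

(iii) *Methods.* The external inputs are the cell problem of [7], Wang's parabolic version [16] of Savin's small perturbation theorem [13], and standard inequalities. The control interpretation of a convex envelope appears in [12]. Regularity by compactness follows [2], and the passage to viscosity solutions follows [4]. Homogenization of a linearized equation is studied, in another setting, in [1].

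### 1.3. Notation and scaling relations

Until Section 3.4 the sample is a Poisson process $\mathcal P$ of intensity $\lambda p(|x|)$ on $\mathbb R^d$. The *trajectory from* a convex body $K$ is $K_0=K$, $K_{k+1}=\operatorname{conv}(\mathcal P\cap\operatorname{int}K_k)$. Given $K_1,\dots,K_k$, the points in $\operatorname{int}K_k$ are again Poisson.

Peel a unit Poisson process in $\{(y,h)\in\mathbb R^{d-1}\times\mathbb R:h>|y|^2/2\}$, and let $s(r)$ be the number of layers containing $(0,r)$. By [7, Theorem 2.12] there is a constant $v>0$, called $1/\alpha$ there, such that
$$\mathbb P\big[|s(r)-r/v|>r^{3/5}\big]=O(r^{-q})\quad\text{for every }q.\tag{1.1}$$
Define
$$N(r)=(\lambda p(r)r^d)^{2/(d+1)},\qquad f(r)=\int_0^r\frac{N(s)}{vs}\,ds .$$
The *profile* of a body with radial function $\rho$ is the function $F=f\circ\rho$ on $S^{d-1}$. It measures position in units of layers. We write $\|\cdot\|$ for the supremum norm, $B\langle x\rangle$ for the ball with constant profile $x$, and $F_k$ for the profile of $K_k$.

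Fix $\delta_*>0$. A radius $R\le2r_0$ is *admissible* if $R\le1$ or $N(R)\ge\lambda^{\delta_*}$. Near such a radius the left side of (R1) is at most a power of $\log N(R)$, and it is bounded if $R\le1$. All estimates are asymptotic as $N=N(R)\to\infty$, uniformly in $\lambda$ and admissible $R$.

A quantity is *negligible* if it is $O(N^{-q})$ for every $q$. An event holds *w.o.p.* if its complement has negligible probability. We write $X\prec Y$ if $|X|\le N^\delta Y$ w.o.p. for every $\delta>0$. The numbers $\delta,\delta'$ are fixed and arbitrarily small, with $\delta'$ much smaller than $\delta$. Our profiles are bounded by a power of $N$, so exceptional events contribute negligibly to moments.

A *chart* at radius $R$ is, up to a rotation, the projective map
$$(y,h)\mapsto R\,(y/\sqrt N,1)/(1+h/N).$$
In a chart, $K_k$ is the epigraph of a convex function $h_k$. The intensity becomes $g\,dy\,dh$ with $g=(p(\rho)/p(R))(1+h/N)^{-d-1}$, where $\rho$ is the norm of the image point.

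A *window* is a region $|y|^2+|h|\le W$ with $W\le N^{1-\delta}$. Put $\nu=W(\log N)^C/N$ and $\beta=Rp'(R)/p(R)$. In a window,
$$g=1+O(\nu),\qquad \partial_h\log g=-\frac{d+1+\beta+O(\nu)}N,\tag{1.2}$$
$$h=\frac{|y|^2}2+v(f(R)-F)+O(\nu W),\qquad \frac{\partial h}{\partial F}=-\frac{v(N+h)}{N(\rho)}.\tag{1.3}$$
The graph $h^x$ of $B\langle x\rangle$ has Hessian $I+O(\nu)$. We use polynomially many deterministic charts, chosen so that each direction has $|y|\le1$ in one of them.

## 2. Applications

### 2.1. Estimating the centre of an elliptical law

**Theorem 2.1.** *Let the sample be Gaussian or Student (including Cauchy), with centre $x_0$ and scatter matrix $\Sigma$. If $d=2$, then*
$$(n/\log n)^{1/2}(m_n-x_0)\xrightarrow{\ \mathcal D\ }\mathcal N(0,2\pi\sigma_*^2\,\Sigma).$$
*If $d\ge3$, then $n^{1/d}|m_n-x_0|$ and its reciprocal are tight.*

Thus for Gaussian data the peeling median has asymptotic efficiency zero relative to the sample mean in every dimension $d\ge2$.

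### 2.2. Size of the last layer

**Theorem 2.2.** *If $d\ge3$ and (R1), (R2) hold, then every moment of the number of vertices of $\mathcal C_n$ is bounded in $n$.*

## 3. Proof of main results

Sections 3.1 and 3.2 show that layers peeled from a ball stay close to balls. Section 3.3 shows that the deviation evolves by the heat equation on the sphere. Sections 3.5 and 3.6 iterate these facts down to the core.

### 3.1. Localization and regularity

Let $\Pi_1,\Pi_2,\dots$ be independent unit Poisson processes on $S^{d-1}\times\mathbb R_+$. Given $K_{k-1}$ with radial function $\rho$, a point $(\theta,t)\in\Pi_k$ *generates* the point $r\theta$ with
$$\int_r^{\rho(\theta)}\lambda p(s)s^{d-1}ds=t,$$
if there is one. Let $K_k$ be the convex hull of the origin and the generated points.

This has the law of the peeling as long as the origin is interior to the layers, which holds w.o.p. at all times considered below. The construction is monotone in $K_0$. We may also *restart* at any time from another body, using the same $\Pi_k$.

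In a chart, $\Pi_k$ becomes a unit Poisson process of points $(y,s)\in\mathbb R^{d-1}\times\mathbb R_+$. Such a point generates $(y,J)$, where $J=J(y,h_{k-1}(y),s)$ solves $\int_h^Jg\,dh'=s$. In a window, (1.2) gives
$$J-h=s(1+O(\nu)),\qquad\partial_hJ=1+(d+1+\beta+O(\nu))\,s/N.\tag{3.1}$$
If $y=\sum\pi_iy_i$ is a convex combination with $(y_i,s_i)\in\Pi_k$, then
$$h_k(y)\le\sum\pi_iJ(y_i,h_{k-1}(y_i),s_i).\tag{3.2}$$
Equality holds for the vertices of the facet above $y$.

The *chain* of a trajectory starts from $Y_0=y$ at time $k$. It moves to a vertex $y_i$ of this facet with probability $\pi_i$, pays the corresponding $s$, and continues from time $k-1$. Let $s_1,s_2,\dots$ be the payments, and let $\mathbf P,\mathbf E$ refer to the chain, with the $\Pi_k$ fixed. Then $(Y_i)$ is a martingale, and
$$h_k(y)=\mathbf E\Big[h_{k-i}(Y_i)+(1+O(\nu))\sum_{j\le i}s_j\Big].\tag{3.3}$$
If $h'$ is a second trajectory driven by the same $\Pi_k$, then (3.2) gives
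$$(h'_k-h_k)(y)\le\mathbf E\big[\Xi_i\,(h'_{k-i}-h_{k-i})(Y_i)\big].\tag{3.4}$$
Here $\Xi_i>0$ is the product of $i$ intermediate values of $\partial_hJ$. Both formulas hold at stopping times. We always stop the chain if it leaves the window. In each application this has negligible probability, and we omit the resulting errors.

The *flat trajectory* $\varphi_j$ is defined by taking the infimum in (3.2) with $J=h+s$. Put $Q_A(y)=y\cdot Ay/2$. Put $G(A)=v(\det A)^{1/(d+1)}$ for $A\ge0$, and $G(A)=0$ otherwise.

**Lemma 3.1.** *W.o.p., for all starting times up to $N^2$, all $N^{-1}\le A\le N$, $N^\delta\le S\le N$ and $|y|\le N$, the flat trajectory from $Q_A$ satisfies*
$$|\varphi_S(y)-Q_A(y)-G(A)S|\le G(A)S^{2/3}.$$

*Proof.* The flat trajectory has the law of the peeling of the epigraph of $Q_A$. A volume preserving affine map reduces each fixed case to (1.1). The quantity $\varphi_S(y)-Q_A(y)$ is the least value of $\mathbf E[Q_A(Y_S-y)+\sum s_j]$ over martingales using the available points, so it increases with $A$. Also $\varphi_S$ is convex in $y$. Hence a union bound over polynomial nets suffices. ∎

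We work on this event from now on. By the proof, the chain of any trajectory satisfies
$$\mathbf E\Big[Q_A(Y_S-y)+\sum_{j\le S}s_j\Big]\ge G(A)(S-S^{2/3}).\tag{3.5}$$

**Lemma 3.2.** *Let $N^\delta\le S\le N^{1/20}$ and $S^{-1}\le A\le S$. Let $Q$ be $Q_A$ plus an affine function, and let $\varphi$ be the flat trajectory from $Q$ at time $k$. Suppose that over $\{|y-y_0|\le S^3\}$ the graphs of $h_k$ and $Q$ lie in a window with $W\ge S^6$ and $\nu S\le1$. If $h_k\le Q$ on this ball, then*
$$h_{k+S}(y_0)\le\varphi_S(y_0)+C\nu S^2G(A).$$
*If $h_k\ge Q$ there, then $h_{k+S}(y_0)\ge\varphi_S(y_0)-C\nu S^2G(A)$.*

*Proof.* Put $b=2G(A)S\le CS^2$, so that $Q\le\varphi_j\le Q+b$ for $j\le S$. Let $\ell$ be an affine function supporting $\varphi_{j+1}$ at $y$. The function $\ell-Q$ has Hessian $-A$ and is at most $b$. So $\{\ell\ge Q\}$ has diameter less than $D=CS^{3/2}$. This set contains $y$ and the vertices of the facet of $\varphi_{j+1}$ above $y$, and those vertices have $s\le b$.

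We compare $h_{k+j}$ with $\varphi_j$ on $\{|y-y_0|\le S^3-jD\}$ by induction, with error $C\nu bj$. The upper bound follows by using that facet in (3.2).

For the lower bound put $\ell'=\ell-C\nu b(j+1)$. If $h_{k+j}(y)\ge\ell'(y)$, we are done, since heights increase with time. Otherwise consider the part of $K_{k+j}$ beyond the hyperplane $h=\ell'$. It is convex and meets the ray over $y$. By induction it misses the rays over $\{|y'-y|=D\}$, so it lies over $\{|y'-y|<D\}$. By (3.1), a point generated over that ball has height at least
$$\min(\varphi_j+s,\;Q+b)-C\nu b(j+1)\ge\ell'.$$
So no generated point lies beyond the hyperplane. ∎

Put $c_0=1/120$.

**Lemma 3.3.** *The trajectory from $B_R=B\langle x\rangle$ satisfies $\|F_j-(x-j)\|\prec1+j^{1-c_0}$ for $j\le N^{1-\delta}$.*

*Proof.* For $N^{\delta'}\le S\le N^{1/20}$, apply Lemma 3.2 with $A=I$ and $W=CS^6$. With (1.3) this gives $F_S=x-S+O(S^{2/3})$. Take $S=\lceil j^{1/40}\rceil$ and iterate, comparing after each block with a larger and a smaller deterministic ball. The total error is $O(jS^{-1/3}+S)$. Small $j$ are covered by monotonicity in time. ∎

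Call a trajectory *$M$-controlled* if $\|F_j-\mu_j\|\le M$ w.o.p. for a deterministic nonincreasing sequence $\mu_j$, where $M\ge N^\delta$. Restarting from $B\langle\mu_j\pm M\rangle$ then shows that
$$\mu_j-\mu_{j+i}=i+O(M+i^{1-c_0/2}),\qquad i\le N^{1-\delta}.\tag{3.6}$$

Next fix $S=\lceil N^{\delta'}\rceil$ and a window with $W\ge S^6$ and $\nu S\to0$. Given $A$, put $\bar G=G(A)/v$ and
$$\tilde h(z,t)=\frac{h_{k+\lfloor r^2t\rfloor}\big(y_0+r(A/\bar G)^{-1/2}z\big)}{\bar Gr^2}.$$
Write $\mathcal Q_\rho=\{|z|<\rho,\ -\rho^2<t\le0\}$. The trajectory is *$\varepsilon$-flat at $(A,r)$* if these graphs lie in the window, $\bar Gr^2\le W$, and for some affine $\ell(z)$,
$$|\tilde h-\ell-|z|^2/2-vt|\le\varepsilon\quad\text{on }\mathcal Q_1 .$$

**Lemma 3.4.** *There are $\varepsilon_0,C>0$ such that the following holds for $\varepsilon\le\varepsilon_0$, $\eta>0$ and large $N$. Suppose the trajectory is $\varepsilon$-flat at $(A,r)$, with $S^{-1/2}\le A\le S^{1/2}$ and $r\ge S^5$. Then on $\mathcal Q_{1/4}$ the function $\tilde h-\ell$ is within $\eta$ of a solution $h^*$ of $\partial_th=G(D^2h)$ with*
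$$\|h^*-|z|^2/2-vt\|_{C^{2,1/2}(\mathcal Q_{1/4})}\le C\varepsilon .$$

*Proof.* Take a sequence of counterexamples with $N\to\infty$, and subtract $\ell$. In the new variables $S$ steps take time $o(1)$, and a ball of radius $S^3$ has diameter $o(1)$. A Hessian $H$ corresponds to $A^{1/2}HA^{1/2}$, at which $G$ equals $\bar G\,G(H)$. So Lemma 3.2 gives the following for $H$ in a compact set of positive definite matrices.

$(*)$ If $\tilde h(\cdot,t)$ lies below (above) a quadratic polynomial with Hessian $H$ near a point, then at time $t+S/r^2$ it lies, at that point, below (above) the polynomial plus $(G(H)+o(1))S/r^2$.

The functions $\tilde h$ are bounded and convex in $z$, hence locally uniformly Lipschitz in $z$. They are nondecreasing in $t$. For large $b$, $(*)$ shows that they stay below the barrier
$$\tilde h(z_0,t_0)+C/b+b|z-z_0|^2/2+2G(bI)(t-t_0),\qquad t\ge t_0,$$
near $z_0$, up to $o(1)$. So a subsequence converges locally uniformly to a continuous function $h^*$.

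If a smooth $\psi$ touches $h^*$ strictly from above, then $D^2\psi\ge0$ at the contact point. Applying $(*)$ at a nearby maximum of $\tilde h-\psi$, with $H=D^2\psi+\eta'I$ and $\eta'\downarrow0$, gives $\partial_t\psi\le G(D^2\psi)$. The reverse inequality for contact from below follows in the same way if $D^2\psi>0$, and otherwise from monotonicity in $t$. Thus $h^*$ is a viscosity solution.

The operator $G$ is degenerate elliptic, and it is smooth and uniformly elliptic near $I$. By [16, Theorem 1.1], a viscosity solution on $\mathcal Q_1$ sufficiently close to $|z|^2/2+vt$ has bounded $C^{2,1/2}$ norm on $\mathcal Q_{1/2}$, with Hessian near $I$. The difference of the two solutions then solves a uniformly parabolic linear equation with Hölder coefficients. The interior Schauder estimate gives the bound $C\varepsilon$, a contradiction. ∎

**Lemma 3.5.** *Let $k\le N^{1-\delta}$. Suppose that either $K_0=B_R$, or $\|F_0-f(R)\|\le M$ with $M\ge1$ and $k\ge MN^\delta$. Then the facets of $K_k$ have angular diameter $\prec N^{-1/2}$, and $\|F_{k-1}-F_k\|\prec1$.*

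*Proof.* For a ball and $k\le N^\delta$, Lemma 3.3 and (1.3) give both bounds up to a factor $N^{C\delta}$, and $\delta$ is arbitrary. In the remaining cases they show that the trajectory is $\varepsilon$-flat at $(I,\sqrt k)$, around every $|y_0|\le1$.

The Taylor polynomial of $h^*$ at the origin has Hessian $H=I+O(\varepsilon)$ and time derivative $G(H)$. It approximates $h^*$ within $C\varepsilon\vartheta^{5/2}$ on $\mathcal Q_{2\vartheta}$. Fix $\vartheta$ with $C\vartheta^{1/2}\le1/4$ and take $\eta=\varepsilon\vartheta^2/4$. For small $\varepsilon$, flatness at $(A,r)$ then implies flatness at $(A^{1/2}HA^{1/2},\vartheta r)$.

After $O(\log N)$ steps we reach $r\asymp S^5$. Throughout, $N^{-C\varepsilon}\le A\le N^{C\varepsilon}$, which is within the allowed range if $\varepsilon$ is small compared with $\delta'$. At this scale flatness prevents the facet above $y_0$ from reaching the boundary of the cylinder. It also gives $h_k(y_0)-h_{k-1}(y_0)\le CS^{11}$. Since $\delta'$ is arbitrary, the lemma follows. ∎

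Put $\Lambda=\lceil N^{\delta'}\rceil$. Under Lemma 3.5 the steps and payments of the chain are at most $\Lambda$. Apply (3.5) with $S=\Lambda$ and $A=\operatorname{diag}(\Lambda^{3(d+1)},1,\dots,1)$. Since $G(A)=v\Lambda^3$, the first coordinate of the chain satisfies
$$\mathbf E\big(Y^{(1)}_\Lambda-Y^{(1)}_0\big)^2\ge\Lambda^{-3(d+1)}.\tag{3.7}$$

### 3.2. Fluctuations of the layers

The next lemma does not use Lemma 3.5.

**Lemma 3.6.** *Let a trajectory be $M$-controlled on $[k-S,k]$, with $S\ge M$. Start its chain at time $k$ from a point $y$ at distance at least $N^{\delta'}\sqrt S$ from the edge of a window. Put $\omega=M/S+S^{-c_0/2}+\nu$ and suppose $\omega\le C$. Then, for every $q$,*
$$\mathbf E\max_{i\le S}|Y_i-y|^{2q}+\mathbf E\Big(\sum_{i\le S}s_i\Big)^q\le C_qS^q,$$
$$\frac{\mathbf{Cov}(Y_S)}S=\frac{2v}{d+1}I+O(\sqrt\omega),\qquad\frac{\mathbf E\sum_{i\le S}s_i}S=\frac{2v}{d+1}+O(\sqrt\omega).$$

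*Proof.* We have $h_j=h^{\mu_j}+O(M)$. With (3.6), this bounds squared step lengths and payments by $CM$. By (3.3), the conditional expectation of the remaining part of $\sum(|Y_i-Y_{i-1}|^2+s_i)$ is always at most $CS$. Expanding the $q$th power of this sum bounds its $q$th moment by $q!(CS)^q$. Burkholder's inequality gives the first claim, so exit from the window is negligible.

Write $\Sigma$ and $\bar s$ for the two normalized quantities. Formulas (3.3) and (3.6) give $\bar s+\operatorname{tr}\Sigma/2=v+O(\omega)$. Formula (3.5) gives $\bar s+\operatorname{tr}(A\Sigma)/2\ge G(A)-O(\omega)$ for $A$ near $I$. Subtract, and take $A=I\pm c\sqrt\omega E$ with $E$ symmetric of norm one. Since $DG(I)=vI/(d+1)$, this determines $\Sigma$, and then $\bar s$. ∎

Put $\chi=1/4$ if $d=2$ and $\chi=0$ if $d\ge3$. For the trajectory from a ball, $\mu_k=\mathbb EF_k(\theta)$ does not depend on $\theta$.

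**Proposition 3.7.** *For the trajectory from $B_R$ and $1\le k\le N^{1-\delta}$, we have $\|F_k-\mu_k\|\prec k^\chi$. Up to a negligible error, $F_k(\theta)$ is a function of the points of $\Pi_1,\dots,\Pi_k$ within angle $N^{\delta'}\sqrt{k/N}$ of $\theta$.*

*Proof.* By Lemma 3.5 and Azuma's inequality, the chain stays within distance $\Lambda^2\sqrt k$ of its start, except with negligible probability. Also $\Xi_i\le2$. Resample all points outside that region and apply (3.4) in both directions. This proves the second claim, since $\delta'$ is arbitrary.

Let $Y,Y'$ be independent chains in the same environment, started at $0$. Let $\Gamma$ be the $\mathbf P$-expected number of *encounters*, that is, of $i\le k$ with $|Y_i-Y_i'|\le5\Lambda$.

*Step 1: if $\Gamma\le\Gamma_0$ w.o.p., then $\|F_k-\mu_k\|\prec\Lambda^C\Gamma_0^{1/2}$.* Divide the sphere into cells of diameter at most $N^{-1/2}$ and measure at least $cN^{-(d-1)/2}$. Let $Z$ be the value of $F_k$ at the pole. For $\iota=(j,E)$, let $Z^\iota$ be its value after $\Pi_j$ is resampled over the cell $E$.

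By Lemma 3.5, resampling raises $h_j$ by at most $\Lambda$. It does not raise $h_j$ farther than $2\Lambda$ from $E$, because the old facets there remain available in (3.2). So (3.4) gives, w.o.p.,
$$(Z-Z^\iota)_+^2\le\xi_\iota:=C\Lambda^2\,\mathbf P[\operatorname{dist}(Y_{k-j},E)\le2\Lambda]^2,\qquad\sum_\iota\xi_\iota\le\Lambda^C\Gamma .$$
Reveal the inputs one at a time, with filtration $\mathcal G_\iota$ and martingale differences $d_\iota$ for $Z$. By exchangeability,
$$\mathbb E[d_\iota^2\mid\mathcal G_{\iota-1}]\le\mathbb E[(Z-Z^\iota)_+^2\mid\mathcal G_{\iota-1}].$$
Also $\|d_\iota\|_q\le C\Lambda$. The convex function inequality and the martingale inequality of [6, Theorems 20.1 and 21.1] now give
$$\|Z-\mathbb EZ\|_q\le C_q\Big(\Big\|\sum\xi_\iota\Big\|_{q/2}^{1/2}+\|\max|d_\iota|\|_q+1\Big)\le C_q\Lambda^C\Gamma_0^{1/2}N^{C/q}.$$
Take $q$ large. Profiles are Lipschitz with a polynomial constant, so a net of directions completes the step.

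*Step 2: from any two starting points, the expected number of encounters in $j$ steps is at most $\Lambda^C\sqrt j$.* Let $D_i$ be the first coordinate of $Y_i-Y'_i$, and put $\phi(x)=(x^2+\Lambda^6)^{1/2}$. Then $\phi(D_i)$ is a submartingale. A block of $\Lambda$ steps can contain an encounter only if it starts with $|D|\le\Lambda^3$. In such a block $\phi''\ge c\Lambda^{-3}$, so by (3.7) the expected gain of $\phi(D)$ is at least $\Lambda^{-C}$. The total expected gain is at most $\mathbf E|D_j-D_0|\le2\Lambda\sqrt j$. This proves the step, and the proposition for $d=2$.

*Step 3: $d\ge3$.* Suppose $\|F_j-\mu_j\|\prec M_0$ for all $j\le N^{1-\delta}$. By Steps 1 and 2 this holds with $M_0=N^{1/4}$. Put $S=\lceil M_0\Lambda^2\rceil$ and $b=\Lambda\sqrt S$. By Lemma 3.6, the increments of $D=Y-Y'$ over blocks of $S$ steps have covariance $S(cI+o(1))$ and moments of order $\sqrt S$.

For small fixed $\eta>0$ let $\phi(x)=(|x|^2+b^2)^{\eta/2}$. Since $d-1\ge2$,
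$$\Delta\phi\ge\eta^2(|x|^2+b^2)^{\eta/2-1},\qquad|D^i\phi|\le C(|x|^2+b^2)^{(\eta-i)/2}\quad(i=2,3).$$
By Taylor's formula the expected gain of $\phi(D)$ in a block is at least $cS(|D|^2+b^2)^{\eta/2-1}$. So the expected number of blocks starting with $|D|\le b$ is at most $C\Lambda^2N^\eta$. The other blocks contain an encounter with negligible probability. Step 2 gives $\Gamma\le\Lambda^CN^\eta\sqrt{M_0}$.

As $\eta$ and $\delta'$ are arbitrary, Step 1 improves $M_0$ to $M_0^{1/4}$. Iterating gives the bound $\prec1$. ∎

A time interval $[0,k]$ is *short* if $k\le N^{1-\delta}$. It is *inner* if $R\le1$ and $k\le f(R)-f(\vartheta R)$ for a fixed $\vartheta>0$.

**Lemma 3.8.** (a) *Let all radii in $[R_1,R]$ be admissible, with $R_1\ge1/2$ or $R_1\ge\vartheta R$. Put $N=N(R_1)$ and $k=\lfloor f(R)-f(R_1)\rfloor$. The trajectory from $B_R$ satisfies $\|F_k-\mu_k\|\prec N^\chi$ and $\mu_k=f(R_1)+O(N^{1-c})$.*

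(b) *Let $[0,k]$ be short or inner, and let $N^\delta k^\chi\le M\le N^{1/3}$. If $\|F_0-f(R)\|\le M$, then the trajectory is $CM$-controlled on $[0,k]$ by the means $\mu_j$ of the trajectory from $B_R$.*

*Proof.* (a) On $[R_1,R]$ we have $N^c\le N(r)\le CN$, and $\log(R/R_1)\prec1$. Put $x_0=f(R)$. Given $x_i$, let $N_i$ be the scale of $B\langle x_i\rangle$, and put $T_i=\lfloor N_i^{1-\delta}\rfloor$ and $\Delta_i=\lceil N_i^{\chi+\delta}\rceil$. Let $x_{i+1}$ be the mean profile after $T_i$ steps from $B\langle x_i\rangle$.

By Proposition 3.7 and (3.6), w.o.p. that trajectory contains $B\langle x_{i+1}\rangle$ at time $T_i-\Delta_i$ and lies inside it at time $T_i+\Delta_i$. Put $t_i=\sum_{j<i}T_j$ and $e_i=\sum_{j<i}\Delta_j$. Monotonicity gives, by induction,
$$K_{t_i+e_i}\subset B\langle x_i\rangle\subset K_{t_i-e_i}.$$
The number of blocks is $\prec N^\delta$. So $e_i\prec N^{\chi+2\delta}$, and $x_i=x_0-t_i+O(N^{1-c})$ by Lemma 3.3.

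Take the last $i$ with $t_i+e_i\le k$. Then $K_k$ lies between two trajectories restarted from $B\langle x_i\rangle$ and run for $k-t_i\pm e_i$ steps. Proposition 3.7 and (3.6) place $F_k$ within $N^{\chi+3\delta}$ of a constant.

(b) The trajectory lies between those from $B\langle f(R)\pm M\rangle$. These are $M$-controlled by their means $\mu_j^\pm$, by Proposition 3.7 and (a). After $\lceil3M\rceil$ steps the larger ball lies inside the smaller. Hence $\mu^+_{j+\lceil3M\rceil}\le\mu^-_j+1$, and (3.6) gives $\mu_j^+-\mu_j^-\le CM$. ∎

### 3.3. Linearization

Let $P_\tau=e^{\tau\Delta}$ be the heat semigroup on $S^{d-1}$.

**Proposition 3.9.** *Let $[k_0,k_1]$ be contained in a short or inner interval. Let $F,F'$ be driven by the same $\Pi_k$ and be $M$-controlled there by the same sequence $\mu_j$. Suppose $M\le N^{1/3}$ and $M\le L^2\le k_1-k_0$. Put*
$$w=F-F',\qquad R_j=f^{-1}(\mu_j),\qquad\tau_j=\frac{\log(R_{k_0}/R_j)}{d+1}.$$
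*Then, w.o.p.,*
$$\|w_{k_1}-P_{\tau_{k_1}}w_{k_0}\|\le C\|w_{k_0}-P_{L^2/N}w_{k_0}\|+CM\big((M/L^2)^{1/4}+M^{-c_0/5}\big).$$

*Proof.* Divide the interval into blocks $[j-S,j]$ with $S\asymp\sqrt{Mt}$ and $S\ge M$, where $t=L^2+j-S-k_0$. For each block use the chart at $R_j$, write $N$ for its scale, and take $W=SN^{3\delta'}$. Put $\omega=M/S+M^{-c_0/2}$ and $\bar\beta=1+|\beta|$. In both the short and the inner case, $\bar\beta t/N\le C$.

Use (1.3) to convert (3.4) to profiles. This gives $w_j(\theta)\le\mathbf E[\Xi\,w_{j-S}(\Theta)]$, where $\Theta$ is the direction of $Y_S$. The weight $\Xi>0$ is $\Xi_S$ times the ratio of the two values of $\partial h/\partial F$.

At time $j-S$ we have $h=|Y_S|^2/2-vS+O(S\omega)$ and $\log(\rho/R_j)=vS(1+O(\omega))/N$. Also $d\log N/d\log\rho=2(d+\beta)/(d+1)$ at $R_j$. Therefore (3.1) gives
$$\Xi=1+\frac1N\Big[(d+1+\beta)\sum_{i\le S}s_i+\frac{|Y_S|^2}2-vS-\frac{2(d+\beta)vS}{d+1}\Big]+O\Big(\frac{\bar\beta S\omega}N\Big).$$
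By Lemma 3.6, the leading part of the expectation of the bracket is $vS/(d+1)$ times
$$2(d+1+\beta)+(d-1)-(d+1)-2(d+\beta)=0.$$
Thus $\mathbf E\Xi=1+O(\bar\beta S\sqrt\omega/N)$, and $\Xi-1$ has $L^2(\mathbf P)$ norm $O(\bar\beta S/N)$.

Let $\psi_j=P_{\tau_j+L^2/N(R)}w_{k_0}$. In the coordinate $y$, we have $|D^i\psi_{j-S}|\le CMt^{-i/2}$ for $i\le4$. By (3.6), $\tau_j-\tau_{j-S}=vS(1+O(\omega))/((d+1)N)$. Taylor's formula and Lemma 3.6 now give
$$\big|\mathbf E[\Xi\,\psi_{j-S}(\Theta)]-\psi_j(\theta)\big|\le CM\frac St\Big(\sqrt\omega+\sqrt{S/t}\Big).$$
So $\sup(w_j-\psi_j)_+$ is at most $(1+C\bar\beta S/N)\sup(w_{j-S}-\psi_{j-S})_+$ plus this error.

The product of the factors over all blocks is bounded. The errors sum to at most $CM((M/L^2)^{1/4}+M^{-c_0/4}\log N)$. Exchanging $F$ and $F'$ gives the lower bound. Finally, $\|\psi_{k_1}-P_{\tau_{k_1}}w_{k_0}\|\le\|w_{k_0}-P_{L^2/N}w_{k_0}\|$. ∎

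### 3.4. De-Poissonization and the outer layers

We return to the i.i.d. sample and define profiles with $\lambda=n$. A *state* is a layer $K$ together with the number $k$ of sample points in its interior. Given the past, these points are i.i.d. with density proportional to $p$ on $K$. We compare them with the Poisson process of intensity $\lambda_Kp$, where $\lambda_K=k/\int_Kp$. Changing $\lambda$ multiplies all profiles by a constant.

Let $B\subset K$ be a ball such that $K\setminus B$ carries a fraction $q\le1-c$ of the mass of $K$. If there are $j$ points in $K\setminus B$, the density of their law with respect to the Poisson law is
$$\frac{\mathbb P[\mathrm{Po}(k(1-q))=k-j]}{\mathbb P[\mathrm{Po}(k)=k]}\le(1-q)^{-1/2}(1+C/k),\tag{3.8}$$
by Stirling's formula. These points determine whether a later layer contains $B$ in its interior, and if so they determine that layer. Hence statements about such layers that hold w.o.p. transfer to the i.i.d. sample. Moreover, the two laws differ by at most $C(q+1/k)$ in total variation.

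Apply Chernoff's bound to a net of centred balls. Outside an event of probability $O(N_0^{-q'})$, for any $q'$, every state at scale $N\ge N_0$ that lies between two balls of radius ratio $1+o(1)$ has
$$\lambda_K/n=1+o(1)\qquad(N_0\to\infty).\tag{3.9}$$

**Lemma 3.10.** *Let $1/2\le R_1<r_0$ satisfy $N=N(R_1)\ge n^{1/(d+1)}$, and let $\delta>0$. There is a deterministic $k$ such that, w.o.p., $F_k$ is within $N^{\chi+\delta}$ of a constant equal to $f(R_1)+O(N^{1-c})$.*

*Proof.* Conditioning on the sample size costs a factor $C\sqrt n$, so we may use a Poisson sample. If $r_0<\infty$, apply Lemma 3.8(a). Otherwise take $R$ large with $N(R)=n^{\delta_*}$. By (R2), w.o.p. fewer than $e=\lceil n^{d\delta_*}\rceil$ points lie outside $B_R$. So $K_k$ lies between layers $k$ and $k-e$ of the trajectory from $B_R$. Apply Lemma 3.8(a) and (3.6), with $\delta_*$ small. ∎

### 3.5. Proof of Theorem 1.1

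**Lemma 3.11.** *Let $d\ge3$. There is $\vartheta\in(0,1)$ such that the following holds for each $\delta\in(0,1/4)$. Let $R\le1$, $M\asymp N^\delta$, $\|F_0-f(R)\|\le M$ and $k=\lfloor f(R)-f(\vartheta R)\rfloor$. For the Poisson trajectory, w.o.p. $F_k$ is within $M/2$ of a constant equal to $f(\vartheta R)+o(N)$.*

*Proof.* Let $F'$ be the trajectory from $B_R$. By Lemma 3.8, both trajectories are $CM$-controlled and $\|F'_j-\mu_j\|\prec1$.

Fix a small $\varepsilon$ and put $k_0=r^2=\lceil CM/\varepsilon\rceil$. By Lemma 3.3, $\|w_{k_0}\|\le2M$, and $F$ is $\varepsilon$-flat at $(I,r)$ at time $k_0$. Lemma 3.4 with $\eta=\varepsilon^2$ shows that $F_{k_0}$ varies by at most $C\varepsilon^{1/4}M$ over chart distance $L=\varepsilon^{1/4}r$. Hence
$$\|w_{k_0}-P_{L^2/N}w_{k_0}\|\le C\varepsilon^{1/4}M,\qquad M/L^2\le C\varepsilon^{1/2}.$$
Proposition 3.9 gives
$$\|F_k-\mu_k-P_\tau w_{k_0}\|\le C_\vartheta\varepsilon^{1/8}M+o(M),\qquad\tau=\frac{\log(1/\vartheta)+o(1)}{d+1}.$$
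By the spectral gap, $P_\tau w_{k_0}$ is within $Ce^{-(d-1)\tau}M$ of a constant, with $C$ depending only on $d$. Choose $\vartheta$ small, and then $\varepsilon$ small. ∎

Choose $\delta$ so small that $N(\vartheta R)^\delta\ge\frac23N(R)^\delta$ for all $R\le1$. Call a state *good* if its profile is within $N(R)^\delta$ of $f(R)$ for some $R\le1$. By Lemma 3.10, w.o.p. the peeling reaches a good state with $R=1/2+o(1)$.

By Lemma 3.11, (3.8) and (3.9), a good state at radius $R$ is followed by a good state at radius $(\vartheta+o(1))R$, except with probability $O(N(R)^{-q})$. Continue until $R\le tn^{-1/d}/2$. The scales decrease geometrically, and the last is of order $t^{2d/(d+1)}$. So the total failure probability is $O(t^{-q})$ for every $q$. The last state contains $\mathcal C_n$ and lies in $B_{tn^{-1/d}}$. This proves the first claim.

If $\mathcal C_n\subset B_{Tn^{-1/d}}$, then $m_n$ is the mean of a nonempty set of sample points in this ball. The expected number of such sets with mean in $B_{tn^{-1/d}}$ is at most
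$$\sum_{j\ge1}\frac{C^jT^{d(j-1)}(jt)^d}{j!}=C(T)\,t^d .$$
Let $t\to0$ and then $T\to\infty$. ∎

### 3.6. Proof of Theorem 1.2

Now $d=2$. Put $\gamma=10^{-5}$. Fix $a\in(0,\gamma^2/100)$, small also in terms of the constant $\kappa$ in (R2). In the next two lemmas the sample is Poisson, and
$$N^{1/100}\le T\le N^{1-a},\qquad M=T^{1/4+\gamma}.$$
A profile is *$T$-smooth* if it varies by at most $CT^{1/4-1/50}$ on arcs of length $T^{2/5}N^{-1/2}$.

**Lemma 3.12.** *Let $\|F_0-f(R)\|\le M$ and $T^{19/20}\le k\le T$.*

(a) *W.o.p. $F_k$ is $T$-smooth.*

(b) *Suppose $F_0$ is $T$-smooth. Let $F'$ be the trajectory from $B_R$, with means $\mu_j$, and put $\tau=\frac13\log(R/f^{-1}(\mu_k))$. Then, w.o.p.,*
$$\|F_k-F'_k-P_\tau(F_0-f(R))\|\le T^{1/4-3\gamma}.$$

*Proof.* Part (b) is Proposition 3.9 with $L=T^{2/5}$, together with Lemma 3.8(b).

For (a), put $S=\lfloor T^{9/10}\rfloor$ and restart at time $k-S$ from $B\langle\mu_{k-S}\rangle$. Call this trajectory $h''$. At time $k$ its profile has oscillation $\prec T^{1/4-1/40}$. Lemma 3.5 applies to both trajectories on $[k-S,k]$.

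By Lemma 3.8(b), both graphs are within $CM$ of $h^{\mu_j}$. By convexity, $\hat w_j=h''_j-h_j$ is bounded by $CM$ and has Lipschitz constant at most $C\sqrt M$.

Let $|y-y'|\le CT^{2/5}$. Run the chain $Y$ of $h$ from $y$, and independently the chain $Y'$ of $h''$ from $y'$. Stop at the first $i$ with $|Y_i-Y'_i|\le2\Lambda$, or at $i=S$. The weights in (3.4) differ from $1$ by $\prec S/N$. Applying (3.4) in both directions gives
$$\hat w_k(y)-\hat w_k(y')\le C\Lambda\sqrt M+\Lambda^CMS/N+CM\,\mathbf P[\text{no meeting}].$$

Before meeting, the martingale $Y-Y'$ keeps its sign. So it reaches size $b=T^{17/40}$ first with probability at most $CT^{2/5}/b=CT^{-1/40}$. By (3.7) and optional stopping, the expected time to meet or reach size $b$ is at most $\Lambda^Cb^2$. This time exceeds $S$ with probability at most $\Lambda^CT^{-1/20}$.

Exchanging $y$ and $y'$ and using (1.3), we find that $F_k$ varies by $\prec MT^{-1/40}$ on the given arcs. ∎

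A bar denotes the mean over the circle. For the trajectory from $B_R$ put
$$V(T,R)=N^{1/2}T^{-1}\operatorname{Var}\bar F_T .$$

**Lemma 3.13.** *There is a constant $\sigma^2\ge2/(9\pi v)$, independent of $p$, such that $V(\lfloor N^{1-a}\rfloor,R)\to\sigma^2$ as $N\to\infty$, uniformly over admissible $R$.*

*Proof.* By Proposition 3.7, covariances of $F_T$ are $\prec T^{1/2}$, and they are negligible beyond angle $N^{\delta'}\sqrt{T/N}$. Hence $V\prec1$.

*Reduction to shorter times.* Let $T^{1-\gamma}\le T'\le T^{1-\gamma/2}$. Divide $[0,T]$ at times $t_i$ into blocks of length $T_i=T'$, except for a last block of length less than $2T'$. Put $u_j=F_j-\mu_j$ and $R_i=f^{-1}(\mu_{t_i})$. Restart at $t_i$ from $B_{R_i}$, and let $\xi_i$ be the centred profile of this trajectory at $t_{i+1}$. The $\xi_i$ are independent.

By Lemma 3.12,
$$u_{t_{i+1}}=P_{\tau_i}u_{t_i}+\xi_i+e_i,\qquad\mathbb Ee_i=0,\qquad\|e_i\|\prec T^{1/4-3\gamma},$$
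with deterministic $\tau_i\le CT/N$. The field $e_i$ has the same range of dependence as $F_T$, so $\operatorname{Var}\bar e_i\prec T^{1/2-6\gamma}\sqrt{T/N}$. Take means over the circle and sum over the at most $T^\gamma$ blocks. The triangle inequality in $L^2$ gives
$$\Big|V(T,R)-\sum_i\frac{T_i}TV(T_i,R_i)\Big|\prec T^{-2\gamma}+(T/N)^{1/2}.\tag{3.10}$$

*Very short times.* Let $\varphi_T$ be the flat trajectory from $y^2/2$, and put $\varphi^\circ=\min(\varphi_T-y^2/2,T^2)$. Define
$$V_\infty(T)=\frac1{2\pi v^2T}\int_{-T}^T\operatorname{Cov}(\varphi^\circ(0),\varphi^\circ(y))\,dy .$$
For $N^\delta\le T\le N^{1/20}$, Lemma 3.2 with $S=T$ and (1.3) give $v(f(R)-F_T)-\varphi^\circ\prec T^{12}/N$ on $|y|\le T$. Therefore
$$V(T,R)-V_\infty(T)\prec T^{13}/N.\tag{3.11}$$

*Convergence.* Use (3.10) and (3.11) with constant intensity and $N=T^{50}$. They give $|V_\infty(T)-V_\infty(T')|\le CT^{-\gamma/3}$ for all $T'\in[T^{1-\gamma},T^{1-\gamma/2}]$. Two times $T_1\in[T_2^{1-\gamma/2},T_2]$ and $T_2$ share the choice $T'=\lceil T_2^{1-\gamma}\rceil$. Chaining these comparisons shows that $V_\infty(T)$ has a finite limit $\sigma^2$. Starting from $T=\lfloor N^{1-a}\rfloor$, a bounded number of applications of (3.10), followed by (3.11), gives $V\to\sigma^2$.

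*Positivity.* Take constant intensity, $T=\lfloor N^{1-a}\rfloor$ and $x=f(R)$. W.o.p. $\bar F_T$ is determined by the points in a shell of mass $\mathsf m=2\pi v\sqrt N\,T(1+o(1))$. Multiply the intensity by $1+\eta$, where $\eta^2\mathsf m=\zeta$ is fixed, and put $\varrho=(1+\eta)^{2/3}$.

By scale invariance, the mean of $\bar F_T$ becomes $\varrho^{-1}$ times the mean for the trajectory from $B\langle\varrho x\rangle$. Since $(\varrho-1)x\le M$, Lemma 3.12(b) shows that the latter mean is $\mu_T+(\varrho-1)x+O(T^{1/4-3\gamma})$. So the mean changes by $\frac23\eta T(1+o(1))$.

The $\chi^2$-divergence between the two laws in the shell is $e^\zeta-1$. By the Cauchy–Schwarz inequality,
$$\operatorname{Var}\bar F_T\ge\tfrac49\eta^2T^2(1+o(1))/(e^\zeta-1).$$
Letting $N\to\infty$ and then $\zeta\to0$ gives $\sigma^2\ge2/(9\pi v)$. ∎

We now follow the i.i.d. sample through a sequence of states. If the $i$th state has profile $F$, put
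$$R_i=f^{-1}(\bar F),\quad N_i=N(R_i),\quad T_i=\lfloor N_i^{1-a}\rfloor,\quad u_i=F-\bar F .$$
The next state is $T_i$ layers later. A state is *good* if it is $T_i$-smooth, satisfies (3.9), and has $\|u_i\|\le N_i^{1/4+\gamma/2}$. Let $b(u)=\pi^{-1}\int u(\theta)\,\theta\,d\theta\in\mathbb R^2$ be the first Fourier coefficient, and put
$$Z_i=n^{-1/6}R_i^{-1/3}b(u_i)=p(R_i)^{1/6}N_i^{-1/4}b(u_i).$$

If $r_0<\infty$, start from the disc $B_{r_0}$. Otherwise use Lemma 3.10 at the large radius with $N=n^{2/3-a}$, and run one more block to obtain smoothness. In both cases the initial state is good w.o.p., with $\|u_0\|\le N_0^{1/4+a/10}$ and $Z_0=o(1)$.

*One block.* Put $\tau_i=\frac13\log(R_i/R_{i+1})$ and $\zeta_i=u_{i+1}-P_{\tau_i}u_i$. Condition on a good state, drop the index $i$ from $N$ and $T$, and first use the Poisson process of intensity $\lambda_Kp$.

By Lemma 3.12, w.o.p. the next state is smooth, $\tau_i=vT(1+o(1))/(3N)$, and
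$$\zeta_i=F'_T-\bar F'_T+O(N^{1/4-2\gamma}),$$
where $F'$ starts from $B_{R_i}$. Replacing the deterministic heat time of that lemma by $\tau_i$ costs only $O(M^2/T)$. In particular, $\|\zeta_i\|\le N^{1/4-a/5}$ w.o.p.

By rotation invariance, $b(F'_T)$ is centred. Its covariance is $\pi^{-1}\int\operatorname{Cov}(F_T'(0),F_T'(\theta))\cos\theta\,d\theta$ times $I$. By the short range of dependence and Lemma 3.13, this equals $2\sigma^2TN^{-1/2}(I+o(1))$.

Set $b(\zeta_i)=0$ if any of these w.o.p. events fails. The block involves a fraction $O(N^{-a})$ of the mass of the state. So by (3.8), passing to the i.i.d. sample changes the mean of $b(\zeta_i)$ by $O(N^{1/4-6a/5})$ and its second moments by $O(N^{1/2-7a/5})$.

Since $b(P_\tau u)=e^{-\tau}b(u)$, we have $Z_{i+1}-Z_i=n^{-1/6}R_{i+1}^{-1/3}b(\zeta_i)$. Write $\ell_i=vT_i/N_i$, so that $\log(R_i/R_{i+1})=\ell_i(1+o(1))$. The increments of $Z$ are bounded by $CN_i^{-a/5}$, and their conditional moments are
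$$\text{mean }O(N_i^{-a/5}\ell_i),\qquad\text{covariance }\frac{2\sigma^2}v\,p(R_i)^{1/3}\ell_i\,(I+o(1)).\tag{3.12}$$

*Summing the blocks.* Stop at the first index $i_*$ with $N_{i_*}\le N_*:=(\log n)^{4/\gamma}$, or at the first failure. The failure probabilities of the blocks sum to $o(1)$, and so do the means in (3.12). Also
$$\int_{R_{i_*}}^{R_0}p(r)^{1/3}\frac{dr}r=\big(\tfrac12+o(1)\big)p(0)^{1/3}\log n .$$
By Doob's inequality, $\max_i|Z_i|\le\log n$ with probability tending to one.

It remains to check that the states stay good. Write $u_i=b(u_i)\cdot\theta+u_i^\perp$. On functions with no harmonics of order $0$ or $1$, we have $\|P_\tau u\|\le Ce^{-4\tau}\|u\|$. For $j<i$ we have $N_j\le CN_i(R_j/R_i)^{4/3}$. There are $O(N_j^a)$ blocks per unit of $\log R$. Hence
$$\|u_i^\perp\|\le C\sum_{j<i}(R_i/R_j)^{4/3}N_j^{1/4+a/10}\le N_i^{1/4+2a}.\tag{3.13}$$
Moreover, $|b(u_i)|\le(\log n)\,p(R_i)^{-1/6}N_i^{1/4}$. For $R_i\le1$ this is $O(N_i^{1/4+\gamma/4})$, by the choice of $N_*$. For $R_i>1$ the same bound holds, since $p(R_i)\ge n^{-Ca}$ by (R2) and $a$ is small.

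So with probability tending to one no failure occurs. The martingale central limit theorem [11] gives
$$Z_{i_*}/\sqrt{\log n}\xrightarrow{\ \mathcal D\ }\mathcal N\big(0,\sigma^2v^{-1}p(0)^{1/3}I\big).$$
Put
$$z=vR_{i_*}b(u_{i_*})/N_{i_*}=v\,n^{-1/2}p(R_{i_*})^{-2/3}Z_{i_*}.$$
Then $(np(0)/\log n)^{1/2}z$ converges to $\mathcal N(0,\sigma_*^2I)$, with $\sigma_*^2=v\sigma^2\ge2/(9\pi)$.

*The last layers.* By (3.13), the state $i_*$ lies between two discs centred at $z$, with radii $R_{i_*}(1\pm CN_*^{-3/4+2a})$. It contains at most a power of $\log n$ points, and $p$ is constant on it up to a factor $1+O(R_{i_*})$. So at a cost $o(1)$ in total variation we may take these points to be uniform, and move the origin to $z$.

Run one block to regain smoothness, and repeat the recursion. Now $\|u\|\le N_*^{1/4+3a}$ at the start. The triangle inequality alone gives $|Z_i|\le CN_*^{3a}$ and $\|u_i^\perp\|\le CN_i^{1/4+3a}$. Therefore, with probability tending to one, the states remain good until $N_i\le N_*^{12a/\gamma}$.

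That state contains $\mathcal C_n$. It lies within distance
$$Cn^{-1/2}N_*^{9a/\gamma}\le Cn^{-1/2}(\log n)^{0.36}$$
of $z$, and this is $o((\log n/n)^{1/2})$. The theorem follows. ∎

## 4. Proofs of applications

*Proof of Theorem 2.1.* Peeling commutes with invertible affine maps, so we may take $x_0=0$ and $\Sigma=I$. The standard Gaussian and Student densities satisfy (R1) and (R2). In the plane all of them have $p(0)=1/(2\pi)$. Apply Theorems 1.1 and 1.2. ∎

*Proof of Theorem 2.2.* Let $j\le n$ and $t=cj^{1/d}$, with $c$ small. If $\mathcal C_n$ has more than $j$ vertices, then either $\mathcal C_n\not\subset B_{tn^{-1/d}}$ or this ball contains more than $j$ sample points. By Theorem 1.1 and Chernoff's bound, both events have probability $O(j^{-q})$ for every $q$. ∎
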